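\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BB}{\mathbb B}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\hh}{\mathbf h}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Smooth local rigidity of genuinely higher rank actions]{Smooth Local Rigidity of Genuinely Higher Rank Homogeneous Actions: Jordan Blocks, Central Extensions and Double Cosets}
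\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every $C^1$-small smooth perturbation of a genuinely higher rank $\R^k\times\Z^l$ translation action on a compact space $L\backslash G/\Gamma$ is smoothly conjugate to a translation action. The group $G$ is any connected Lie group. This removes the hypotheses on roots, weights and invariant symplectic forms from the theorem of Vinhage and Wang. The proof combines the geometric method with property (T) of the universal central extension, and obtains smoothness from fast stable holonomies instead of normal forms.
\end{abstract}

\maketitle

\section{Introduction}

An action is locally rigid when its small perturbations belong, after a change of coordinates, to an explicit family of models. More precisely, an action $\alpha$ of $A=\R^k\times\Z^l$ on a compact manifold is \emph{$C^{p,q,r}$-rigid} if every $C^p$ action that is sufficiently $C^q$-close to $\alpha$ on a compact generating set is $C^r$ conjugate to a model. When $\alpha$ acts by translations on a homogeneous space, the models are the nearby translation actions.

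Katok and Spatzier \cite{KS2} proved $C^{\infty,1,\infty}$-rigidity for the standard higher rank Anosov actions. For partially hyperbolic actions, Damjanovi\'c and Katok \cite{DK2} introduced the \emph{geometric method}, which builds the conjugacy along paths in coarse Lyapunov foliations. Vinhage and Wang \cite{VW} extended the method to genuinely higher rank actions on quotients of a semisimple group $G$ or of a semidirect product $G\ltimes_\rho\R^n$.

Their theorem has three limitations. First, the conjugacy is shown to be smooth only if no root and no weight vanishes on the acting group. Otherwise the model may have Jordan blocks, and the conjugacy is only shown to be H\"older. Second, no conjugacy is obtained if $\rho$ preserves a nonzero alternating form and some weight vanishes on the acting group. Third, double coset spaces and nonabelian radicals are not treated. A KAM argument of Z.~J.~Wang \cite{W3} reaches such actions, but requires the perturbation to be small in $C^{\ell_0}$ for some $\ell_0$ depending on the action.

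We remove all three limitations and keep the $C^1$ topology. The precise statement is Theorem \ref{thm:main}.

\begin{theorem}
Every genuinely higher rank translation action on a compact space $L\backslash G/\Gamma$ is $C^{\infty,1,\infty}$-rigid.
\end{theorem}

The proof is the same for all $G$. It uses no result of \cite{VW} and no classification of root systems.

\subsection{Outline of the paper}
Sections \ref{sec:setting} and \ref{sec:statement} contain the definitions and results, and Section \ref{sec:history} compares them with earlier work. Sections \ref{sec:geom1} and \ref{sec:geom2} describe the Lyapunov structures of the model and of a perturbation. In Section \ref{sec:alg} we show that the stable relations define a central extension of $G$. In Sections \ref{sec:top} and \ref{sec:lattice} this extension acts on a bundle attached to the perturbation, and we prove that its kernel acts trivially. Section \ref{sec:proof} constructs the conjugacy and shows that it is smooth.

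\section{The setting}\label{sec:setting}

Let $G$ be a nontrivial connected Lie group with Lie algebra $\mf g$, let $\Gamma$ be a cocompact lattice, and let $i_0:A\to G$ be a continuous homomorphism. Let $L\subset G$ be a compact subgroup which commutes with $i_0(A)$ and acts freely on $G/\Gamma$. Freeness is automatic if $\Gamma$ is torsion-free. The \emph{translation action} on $M=L\backslash G/\Gamma$ is
\[
\alpha(a)(Lx\Gamma)=L\,i_0(a)x\,\Gamma .
\]
Inside $G$ we write $a$ for $i_0(a)$.

\subsection{Lyapunov decomposition}
Regard $A$ as a subgroup of $V=\R^{k+l}$. For $\lambda\in V^*$, let $\mf g_\lambda$ be the largest $\Ad(A)$-invariant subspace on which the eigenvalues of each $\Ad(a)$ have modulus $e^{\lambda(a)}$. Then
\[
\mf g=\mf g_0\oplus\mf p,\qquad \mf p=\bigoplus_{\lambda\in\Lambda}\mf g_\lambda,\qquad [\mf g_\lambda,\mf g_\mu]\subset\mf g_{\lambda+\mu},
\]
where $\Lambda$ is the set of $\lambda\neq0$ with $\mf g_\lambda\ne0$. The center of $\mf g$ lies in $\mf g_0$. Therefore the \emph{neutral subgroup}
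\[
N=\{g\in G:\Ad(g)\mf g_\lambda=\mf g_\lambda\text{ for all }\lambda\}
\]
is closed with Lie algebra $\mf g_0$. It contains $L$ and $i_0(A)$.

For an open ray $\chi\subset V^*$ and for $v\in V$, put
\[
\mf u_\chi=\bigoplus_{\lambda\in\chi}\mf g_\lambda,\qquad \mf u_v=\bigoplus_{\lambda(v)<0}\mf g_\lambda .
\]
These nilpotent subalgebras define the \emph{coarse Lyapunov subgroups} $U_\chi$ and the \emph{stable subgroups} $U_v$, all normalized by $N$. We only consider rays on lines that meet $\Lambda$, and $\chi(v)$ denotes the common sign of the numbers $\lambda(v)$, $\lambda\in\chi$.

A vector $v$ is \emph{regular} if $\lambda(v)\ne0$ for all $\lambda\in\Lambda$. The components of the regular set are the \emph{chambers}. A \emph{wall vector} for $\chi$ is a vector $w$ with $\chi(w)=0$ and $\lambda(w)\neq0$ for all $\lambda\in\Lambda\setminus\R\chi$. If $v$ is near such a $w$ and $\chi(v)<0$, then $v$ is regular and $U_v=U_\chi\ltimes U_w$.

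\subsection{Examples}
The following actions satisfy our hypothesis, but their $C^{\infty,1,\infty}$-rigidity does not follow from \cite{VW} or \cite{W3}.

\begin{example}
Take $G=SL(4,\R)$ and $i_0(t,s)=\operatorname{diag}(e^t,e^t,e^s,e^{-2t-s})$. One may also insert $se^t$ in position $(1,2)$, as in \cite[Example 2.2]{VW}. One root vanishes on $A$, and the second action has Jordan blocks.
\end{example}

\begin{example}
Let $\Gamma_0\subset SL(d,\R)$, $d\ge3$, be a cocompact lattice preserving a lattice in $\mf{sl}(d,\R)$. Form the semidirect product with $\rho=\Ad\oplus\Ad$, and let $A$ be the positive diagonal group. If $B$ is the Killing form, then $\rho$ preserves the alternating form $B(\xi,\eta')-B(\eta,\xi')$ on pairs $(\xi,\eta)$, $(\xi',\eta')$. Since $0$ is a weight, \cite{VW} gives no conjugacy of any regularity.
\end{example}

\section{Statement of main results}\label{sec:statement}

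\begin{definition}
The action $\alpha$ is \emph{genuinely higher rank} if, for every line $\ell\subset V^*$ through $0$, the spaces $\mf g_\lambda$ with $\lambda\notin\ell$ generate the Lie algebra $\mf g$.
\end{definition}

By Corollary \ref{cor:ghr}, this says that $\mf g$ has no nonzero quotient whose exponents lie on one line. This is condition $(*)$ of \cite{VW}: the lifted action on $G$ has no rank one factor.

\begin{definition}
Let $N_L$ be the normalizer of $L$ in $N$. A \emph{standard perturbation} of $\alpha$ is the translation action on $M$ defined by a continuous homomorphism $i:A\to N_L/L$ close to the one induced by $i_0$.
\end{definition}

For trivial $L$ this is the definition in \cite{VW}. All actions below are jointly continuous.

\begin{theorem}\label{thm:main}
Let $\alpha$ be genuinely higher rank, and let $\wt\alpha$ be an action of $A$ on $M$ by $C^1$ diffeomorphisms which is sufficiently $C^1$-close to $\alpha$ on a fixed compact generating set.
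\begin{enumerate}
\item There are a homeomorphism $h$ of $M$ and a standard perturbation $\alpha_i$ such that $\wt\alpha(a)\circ h=h\circ\alpha_i(a)$ for all $a\in A$. As $\wt\alpha\to\alpha$, we have $h\to\mathrm{id}$ uniformly and $i\to i_0$ uniformly on compact sets.
\item If $\wt\alpha$ acts by $C^\infty$ diffeomorphisms, then $h$ is a $C^\infty$ diffeomorphism.
\end{enumerate}
\end{theorem}

\begin{corollary}
Every genuinely higher rank action on a symmetric or twisted symmetric space in the sense of \cite{VW} is $C^{\infty,1,\infty}$-rigid. Roots and weights may vanish on $A$, and $\rho$ may have a symplectic contribution.
\end{corollary}

\section{History of the rigidity problem}\label{sec:history}

\subsection{Previous work}
The geometric method was developed for restrictions of Weyl chamber flows in \cite{DK2,D,W1,W2,V}. Its algebraic input was the work of Steinberg \cite{St} and Deodhar \cite{De} on central extensions. Vinhage \cite{V} replaced explicit computations by the Lie criterion of Gleason and Palais, and \cite{VW} treated nongeneric and twisted actions. Smoothness in these papers comes from normal forms, as in \cite{KS2}, and needs elements that act isometrically on a coarse Lyapunov foliation. The case of Jordan blocks is left open in \cite{VW}. The recent applications of the method to centralizers \cite{Wa1,Wa2,WW} concern diagonal models, and the nongeneric theorem of \cite{Wa2} retains the restriction on symplectic representations with zero weights.

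The KAM method was introduced for toral automorphisms in \cite{DK1}. The preprint \cite{W3} uses it to prove $C^{\infty,\ell_0,\infty}$-rigidity for a large class of symmetric and twisted examples. It also identifies double cosets, twisted spaces and nonsemisimple actions as the obstacles to the geometric method in the genuinely higher rank case. For these actions Theorem \ref{thm:main} gives $\ell_0=1$, without assuming that the lattice is irreducible or split.

\subsection{Borrowed and new ingredients}
We take the canonical projections from \cite{DK2}; their global existence on a cover also appears in \cite{Wa1}. The use of a central extension together with the Gleason--Palais criterion comes from \cite{V,VW}. Related actions of free products occur in \cite{SV,DSVX}, and similar amalgams of contracting subgroups in \cite{Ab,CT}. Deducing smoothness from a transitive group of smooth maps, followed by subelliptic regularity, is the scheme of \cite{KS1,KS2}. Holonomies between coarse Lyapunov leaves were used in \cite{KSa,FKS}.

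Three steps are new. We prove centrality for every $G$ by crossing the walls between chambers. We do not lift the perturbed action to the universal central extension $G'$, which is the step that fails in \cite{VW} for symplectic representations with zero weights. Instead $G'$ acts on an auxiliary bundle, and property (T) shows that the kernel of $G'\to G$ acts trivially. Finally, we write each right translation of a coarse Lyapunov leaf as a composition of fast stable holonomies, so that isometric elements are not needed.

\subsection{Future directions}
We do not treat actions whose lift to $G$ has a rank one factor, such as $\Z^2$ actions on irreducible quotients of $SL(2,\R)\times SL(2,\R)$. These are included in \cite{W3} under its stronger closeness assumption.

\section{Geometric preparatory step I: Lyapunov structures and central extensions}\label{sec:geom1}

\subsection{Lyapunov structures}

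\begin{lemma}\label{lem:ideal}
Let $\mf h=\bigoplus\mf h_\lambda$ be a Lie algebra graded by a vector space, and let $\ell$ be a subspace of that vector space. The subalgebra generated by the $\mf h_\lambda$, $\lambda\notin\ell$, is an ideal, and it equals
\[
\sum_{\lambda\notin\ell}\mf h_\lambda\ +\sum_{\lambda,\mu\notin\ell,\ \lambda+\mu\in\ell}[\mf h_\lambda,\mf h_\mu].
\]
\end{lemma}

\begin{proof}
The displayed space contains the generators and lies in the subalgebra they generate. It is invariant under $\ad\mf h_\nu$ for $\nu\in\ell$ by the Jacobi identity. For $\nu\notin\ell$ it contains all of $[\mf h_\nu,\mf h]$.
\end{proof}

\begin{corollary}\label{cor:ghr}
The action is genuinely higher rank if and only if no nonzero quotient of $\mf g$ has all its exponents on one line. In that case $\mf g$ is perfect, its simple quotients have real rank at least two, and for every line $\ell$ and every $\nu\in\ell$,
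\begin{equation}\label{eq:brackets}
\mf g_\nu=\sum_{\lambda,\mu\notin\ell,\ \lambda+\mu=\nu}[\mf g_\lambda,\mf g_\mu].
\end{equation}
\end{corollary}

\begin{proof}
Ideals are $\Ad(G)$-invariant, hence graded. The equivalence and \eqref{eq:brackets} thus follow from Lemma \ref{lem:ideal}, and \eqref{eq:brackets} gives perfectness. On a simple quotient, the derivations acting by $\lambda(v)$ in degree $\lambda$ are inner, commute and are diagonalizable over $\R$. They span a space of dimension at least two.
\end{proof}

From now on $\alpha$ is genuinely higher rank.

\begin{lemma}\label{lem:embed}
Let $n,n'\in N$, $\xi\in\mf u_v$ and $\xi'\in\mf u_{v'}$. If $n\exp\xi=n'\exp\xi'$, then $\xi=\xi'$. Moreover, $\xi$ depends continuously on $n\exp\xi\in NU_v$.
\end{lemma}

\begin{proof}
The operator $\ad\xi$ strictly lowers $\lambda(v)$. So it is nilpotent, and the block diagonal part of $\Ad(n\exp\xi)$ is $\Ad(n)$. Hence $n\exp\xi$ continuously determines the unipotent operator $e^{\ad\xi}$ and its logarithm $\ad\xi$. Finally, $\ad$ is injective on $\mf p$.
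\end{proof}

In particular, $\exp:\mf u_v\to U_v$ is a diffeomorphism.

\subsection{The universal Lie central extension}
Since $\mf g$ is perfect, it has a universal central extension
\[
0\to\mf z\to\mf g'\to\mf g\to0 .
\]
The algebra $\mf g'$ is perfect and finite-dimensional, and it maps over $\mf g$ to every central extension of $\mf g$ \cite[\S7.9]{We}. Let $G'$ be the simply connected group with Lie algebra $\mf g'$, and let $\pi':G'\to G$ be the projection. Write $\Gamma'$, $N'$, $L'$ for the preimages of $\Gamma$, $N$, $L$. The identity component of $\Gamma'$ is $\exp\mf z$. The quotient $\Gamma'/\exp\mf z$ is a cocompact lattice in the universal cover of $G$, so it is finitely generated.

\begin{lemma}\label{lem:T}
Every continuous homomorphism $\Gamma'\to\R$ is trivial.
\end{lemma}

\begin{proof}
The simple factors of a Levi subgroup $S'\subset G'$ have real rank at least two, so $S'$ has property (T) \cite[Theorem 3.5.4]{BHV}. Consider a continuous affine isometric action of $G'$ on a Hilbert space. By the Delorme--Guichardet theorem \cite[Theorem 2.12.4]{BHV}, $S'$ fixes a point $p$.

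Grade $\mf g'$ by the weights of a split Cartan subalgebra of $S'$. If $\xi$ has nonzero weight, some $s\in S'$ satisfies $s^j\exp(\xi)s^{-j}\to e$. Then
\[
\|\exp(\xi)p-p\|=\|s^j\exp(\xi)s^{-j}p-p\|\to0,
\]
so $\exp\xi$ fixes $p$. By Lemma \ref{lem:ideal}, such $\xi$ generate an ideal. This ideal contains the Levi subalgebra, so the quotient is solvable and perfect, hence zero. Thus $G'$ fixes $p$, and $G'$ has property (T).

The space $G'/\Gamma'=G/\Gamma$ has a finite invariant measure. Therefore $\Gamma'$ has property (T) and compact abelianization \cite[Theorem 1.7.1, Corollary 1.3.6]{BHV}.
\end{proof}

\subsection{Useful facts}
We use the following standard facts. The second is a consequence of Baire's theorem, and the third of degree theory.

\begin{fact}\label{fact:gen}
The abstract subgroup generated by connected Lie subgroups is the connected Lie subgroup whose Lie algebra is generated by theirs.
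\end{fact}

\begin{fact}\label{fact:baire}
If compact sets $K_1\subset K_2\subset\cdots$ together generate a locally compact group, then each compact subset lies in some $(K_m\cup K_m^{-1}\cup\{e\})^m$.
\end{fact}

\begin{fact}\label{fact:degree}
Fix an embedding of a closed $d$-ball in a $d$-manifold. The image of any sufficiently $C^0$-close map contains the image of the ball of half the radius under the fixed embedding.
\end{fact}

\section{Geometric preparatory step II: lifting the perturbation}\label{sec:geom2}

A quantity is called \emph{small}, and two objects are called \emph{close}, if the quantity or the distance tends to $0$ as $\wt\alpha\to\alpha$, uniformly in the base point. By Fact \ref{fact:baire}, $\wt\alpha(a)$ is $C^1$-close to $\alpha(a)$ for $a$ in any fixed compact set.

Choose an $\Ad(L)$-invariant inner product on $\mf g$ for which the $\mf g_\lambda$ are orthogonal. The right-invariant metric on $G$ descends to $Y=L\backslash G$ and to $M=Y/\Gamma$. Denote the natural projections by
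\[
q:G\to Y,\qquad \pr:Y\to N\backslash G .
\]
The components of the fibers of $\pr$ form the \emph{neutral foliation}. Since $N$ is closed, two nearby points in the same fiber lie in one short neutral plaque.

For $a$ in a compact set, $\wt\alpha(a)$ has a unique lift to $Y$ close to the translation by $a$, and this lift commutes with $\Gamma$. The group $A$ is defined by relations in a compact set, so these lifts generate an action on $Y$. We use the same notation for objects on $M$ and on $Y$.

\subsection{Invariant foliations}\label{sec:fol}
Choose a finite set $\BB=-\BB\subset A$ of regular elements which meets every chamber and contains the following.
\begin{itemize}
\item An element $a_0$ for which the numbers $\lambda(a_0)$, $\lambda\in\Lambda\cup\{0\}$, are distinct.
\item For each $\chi$, two elements $a_\pm$ whose directions are so near $\pm w$, for a fixed wall vector $w$ of $\chi$, that
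\begin{equation}\label{eq:apm}
U_{a_\pm}=U_\chi\ltimes U_{\pm w},\qquad \lambda(a_\pm)<\mu(a_\pm)\quad\text{if }\pm\lambda(w)<0,\ \mu\in\chi ,
\end{equation}
for $\lambda,\mu\in\Lambda$.
\end{itemize}
After replacing $\BB$ by a large multiple, there is $\theta<1/2$ such that for $a\in\BB$ and $c\in\BB\cup(\BB+\BB)$,
\begin{equation}\label{eq:rates}
\|\Ad(a)|_{\mf u_a}\|<\theta,\qquad \|\Ad(c)^{\pm1}|_{\mf g_0}\|<(2\theta)^{-1}.
\end{equation}
Indeed, under multiplication of $\BB$ the first norm decays exponentially and the second grows polynomially. We may also assume that $\|\Ad(a)|_{\mf g_\lambda}\|\,\|\Ad(a)^{-1}|_{\mf g_\mu}\|<1/2$ whenever $\lambda(a)<\mu(a)$.

The spaces $\mf g_\lambda$ define a dominated splitting of $TM$ for $\alpha(a_0)$. It persists as a nearby splitting $\bigoplus\wt E_\lambda$ for $\wt\alpha(a_0)$. A dominated splitting with given dimensions is unique, so every $\wt\alpha(b)$, $b\in A$, preserves it. The inequalities above persist for the corresponding bundles.

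For $a\in\BB$, let $\wt W_a$ be the stable foliation of $\wt\alpha(a)$. It is tangent to $\bigoplus_{\lambda(a)<0}\wt E_\lambda$, and every $C^1$ curve tangent to this bundle lies in a leaf. So $\wt W_a$ is invariant under the whole action.

The neutral foliation is smooth and normally hyperbolic for $\alpha(a_0)$. The Hirsch--Pugh--Shub theorem \cite[Theorems 6.8, 7.1, 7.2]{HPS} gives a foliation $\wt{\mc N}$ with $C^1$ leaves tangent to $\wt E_0$, and a homeomorphism $\hh$ of $M$ close to the identity which carries the neutral foliation to $\wt{\mc N}$. Moreover, $\hh^{-1}\wt\alpha(a_0)\hh(y)$ lies in a small neutral plaque around $\alpha(a_0)y$. Lift $\hh$ to $Y$, close to the identity, and put
\[
\ol\alpha=\hh^{-1}\wt\alpha\,\hh,\qquad \ol W_a=\hh^{-1}\wt W_a .
\]
Then $\pr\circ\,\ol\alpha(a_0)=\pr$. Below, $B_r$ is the closed $r$-ball in $\mf p$.

\begin{lemma}\label{lem:chain}
There is $r_0>0$, depending only on $\alpha$, with the following property. Let $a\in\BB$ and $x_{j+1}=b_jx_j$, where the $b_j\in N$ are close to $a$. If a coset $Nx'$ meets $\exp(B_{r_0})x_j$ for all $j\ge0$, then it meets $\exp(B_{r_0}\cap\mf u_a)x_0$. If it does so for all $j\in\Z$, then $Nx'=Nx_0$.
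\end{lemma}

\begin{proof}
The map $\xi\mapsto N\exp\xi$ is a chart of $N\backslash G$ on some ball in $\mf p$. Choose $r_0$ so that this ball contains $B_{r_0}$ and all the sets $\Ad(b_j)B_{r_0}$. Write $Nx'=N\exp(\xi_j)x_j$ with $\xi_j\in B_{r_0}$. Then $\xi_{j+1}=\Ad(b_j)\xi_j$. Each $\Ad(b_j)$ contracts $\mf u_a$ and expands $\mf u_{-a}$ by a factor of at least two. Boundedness of $(\xi_j)$ gives both claims.
\end{proof}

If $a\in\BB$ and $\ol\alpha(a)$ preserves $\pr$, then every $x\in G$ belongs to such a sequence with $x_0=x$ and $q(x_j)=\ol\alpha(a)^jq(x)$. We call it an \emph{$a$-chain} of $x$.

\begin{lemma}\label{lem:pr}
For every $a\in A$ we have $\pr\circ\,\ol\alpha(a)=\pr$.
\end{lemma}

\begin{proof}
It suffices to treat $a$ in a compact generating set. Let $(x_j)$ be an $a_0$-chain of $x$. By commutativity, the coset $\pr(\ol\alpha(a)q(x_j))$ does not depend on $j$. The point $\ol\alpha(a)q(x_j)$ is close to $q(ax_j)$ and $a\in N$, so this coset meets $\exp(B_{r_0})x_j$. Apply Lemma \ref{lem:chain}.
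\end{proof}

\begin{lemma}\label{lem:sep}
Let $c\in\BB\cup(\BB+\BB)$ and $\pr(y')=\pr(y'')$. If
\[
d(\wt\alpha(c)^j\hh y',\wt\alpha(c)^j\hh y'')=O(\theta^j)\quad\text{as }j\to+\infty,
\]
then $y'=y''$.
\end{lemma}

\begin{proof}
The points $\ol\alpha(c)^jy'$ and $\ol\alpha(c)^jy''$ lie in one fiber of $\pr$, and their distance tends to zero. For large $j$ their images under $\hh$ therefore lie in one short plaque of $\wt{\mc N}$. They are joined there by a curve of length $O(\theta^j)$ tangent to $\wt E_0$. By \eqref{eq:rates}, its preimage under $\wt\alpha(c)^j$ has length $O(2^{-j})$.
\end{proof}

\subsection{Canonical projections}

\begin{proposition}\label{prop:proj}
Let $a\in\BB$, $x\in G$ and $u\in U_a$.
\begin{enumerate}
\item The leaf $\ol W_a(q(x))$ has exactly one point $\sigma_a(u,x)$ over $Nux$, and all its points arise in this way.
\item The map $\sigma_a$ is continuous. For $u$ in a fixed compact set, $\sigma_a(u,x)$ is close to $q(ux)$.
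\item If $b\in\BB$ and $u\in U_\chi\subset U_a\cap U_b$, then $\sigma_a(u,x)=\sigma_b(u,x)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Uniqueness follows from Lemma \ref{lem:sep} with $c=a$.

Fix $r>0$ much smaller than $r_0$ and independent of the perturbation. The stable manifold theorem gives parametrizations of the local leaves,
\[
e_x:B_r\cap\mf u_a\to\ol W_a(q(x)),
\]
which are jointly continuous and close to $\xi\mapsto q(\exp(\xi)x)$. The forward orbit of $e_x(\xi)$ under $\ol\alpha(a)$ stays within $3r$ of that of $q(x)$. By Lemmas \ref{lem:chain} and \ref{lem:pr},
\[
\pr(e_x(\xi))=N\exp(\eta_x(\xi))x,\qquad \eta_x(\xi)\in\mf u_a .
\]
The map $\eta_x$ is jointly continuous and close to the identity. By Fact \ref{fact:degree}, its image contains $B_{r/2}\cap\mf u_a$. Thus, for $\log u\in B_{r/2}$, the point $\sigma_a(u,x)$ exists, lies in the local leaf, and is close to $q(ux)$. For such $u$, continuity follows from uniqueness and compactness of $B_r$.

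For general $u$, take an $a$-chain $x_j=n_jx$ and put $u_j=n_jun_j^{-1}$. Then $Nu_jx_j=Nux$ and $|\log u_j|\le2^{-j}|\log u|$. For large $j$, the required point is
\[
\sigma_a(u,x)=\ol\alpha(a)^{-j}\sigma_a(u_j,x_j).
\]
When $u$ ranges over a compact set, $j$ can be fixed, $n_j$ is close to $a^j$, and $n_j$ can locally be chosen continuous in $x$. This proves (2). Every point of the leaf has an iterate in a local leaf, so it lies over a coset in $NU_ax_j=NU_ax$. This completes (1).

For (3), define $x_j$ and $u_j$ using a $b$-chain instead. The map $\ol\alpha(b)$ preserves $\ol W_a$ and $\pr$, so
\[
\ol\alpha(b)^j\sigma_a(u,x)=\sigma_a(u_j,x_j).
\]
Since $u\in U_b$, we have $u_j\to e$, and for large $j$ this point lies in the local $\ol W_a$ leaf of $q(x_j)$. Applying $\wt\alpha(a)^j$ after $\hh$ gives
\[
d\big(\wt\alpha(a+b)^j\hh\,\sigma_a(u,x),\ \wt\alpha(a+b)^j\hh\,q(x)\big)=O(\theta^j).
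\]
The same estimate holds for $\sigma_b(u,x)$. Apply Lemma \ref{lem:sep} with $c=a+b$.
\end{proof}

\section{Algebraic preparatory step: the stable relations}\label{sec:alg}

Take the free product of the groups $U_\chi$. For each regular $v$, impose all relations that hold in $G$ among the $U_\chi$ with $\chi(v)<0$. Call the resulting group $\wh G$. The natural map $\pi:\wh G\to G$ is onto by Fact \ref{fact:gen}.

For any $v$, the subgroup $\wh U_v$ generated by the copies $\wh U_\chi$ with $\chi(v)<0$ maps isomorphically onto $U_v$. We write $\wh u$ for the lift of $u$. Conjugation by $n\in N$ on the factors defines an automorphism $c_n$ of $\wh G$.

\begin{theorem}\label{thm:central}
The group $\wh G$ is perfect, and $\ker\pi$ is central. If $\pi(d)=n\in N$, then $c_n$ is conjugation by $d$.
\end{theorem}

We need two lemmas.

\begin{lemma}\label{lem:gen}
The group $\wh G$ is perfect. For each line $\ell$, it is generated by the $\wh U_\psi$ with $\psi\not\subset\ell$.
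\end{lemma}

\begin{proof}
Let $\chi\subset\ell$. By \eqref{eq:brackets}, $\mf u_\chi$ is spanned by brackets $[\xi,\eta]$ with $\xi\in\mf g_\lambda$, $\eta\in\mf g_\mu$, $\lambda,\mu\notin\ell$ and $\lambda+\mu\in\chi$. The functionals $\lambda$ and $\mu$ are linearly independent, so both are negative at some regular $v$.

Consider the connected subgroup of $U_v$ generated by $U_{\R_+\lambda}$ and $U_{\R_+\mu}$. Its commutator subgroup contains $\exp t[\xi,\eta]$ for all $t$. The same holds for the lifts, because $\wh U_v\cong U_v$. These one-parameter groups generate $U_\chi$, which proves both assertions.
\end{proof}

Let $\wh N$ be the subgroup of those $d\in\pi^{-1}(N)$ for which conjugation by $d$ equals $c_{\pi(d)}$. Let $\wh G_\chi$ be the subgroup generated by $\wh U_\chi$ and $\wh U_{-\chi}$.

\begin{lemma}\label{lem:rank1}
If $d\in\wh G_\chi$ and $\pi(d)\in N$, then $d\in\wh N$.
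\end{lemma}

\begin{proof}
Let $\psi\ne\pm\chi$, and choose a wall vector $w$ for $\chi$ with $\psi(w)<0$. The relations in the two chambers adjacent to $w$ show that $\wh U_\chi$ and $\wh U_{-\chi}$ normalize $\wh U_w$. Hence $d$ normalizes $\wh U_w$.

For $u\in U_\psi$, the elements $d\wh ud^{-1}$ and $c_{\pi(d)}(\wh u)$ both lie in $\wh U_w$ and have the same image in $G$. So they are equal. By Lemma \ref{lem:gen}, such $\wh u$ generate $\wh G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:central}]
Suppose first that $G$ is simply connected. In this proof, ``small'' means in a sufficiently small neighborhood of $e$.

\emph{Step 1: one wall.} The subalgebra generated by $\mf u_{\pm\chi}$ has the form $\mf u_{-\chi}\oplus\mf k_\chi\oplus\mf u_\chi$ with $\mf k_\chi\subset\mf g_0$. The corresponding connected subgroup is $\pi(\wh G_\chi)$. By Lemma \ref{lem:rank1}, $\exp\mf k_\chi\subset\pi(\wh N)$. The $\mf k_\chi$ span $\mf g_0$ by \eqref{eq:brackets}, so $\pi(\wh N)$ contains the identity component $N^\circ$.

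The subgroup $Z=\wh N\cap\ker\pi$ is central. In $\wh G/Z$, write $\ol u$ for the image of $\wh u$. For $n\in N^\circ$, write $\ol n$ for the unique element of $\wh N/Z$ over $n$. Then $n\mapsto\ol n$ is a homomorphism, and $\ol n\,\ol u\,\ol n^{-1}=\ol{nun^{-1}}$.

Let $u'\in U_{-\chi}$ and $u\in U_\chi$ be small. The inverse function theorem in $\pi(\wh G_\chi)$ gives $u'u=u_1n_1u_1'$ with small $u_1\in U_\chi$, $n_1\in\exp\mf k_\chi$ and $u_1'\in U_{-\chi}$. The element $\wh u_1^{-1}\wh u'\wh u\,(\wh u_1')^{-1}$ of $\wh G_\chi$ lies over $n_1$, hence in $\wh N$. Therefore $\ol u'\,\ol u=\ol u_1\ol n_1\ol u_1'$. Moving a small $n\in N^\circ$ across the factors, we get
\begin{equation}\label{eq:swap}
\ol u'\,\ol n\,\ol u=\ol u_2\,\ol n_2\,\ol u_2'
\end{equation}
with small $u_2\in U_\chi$, $n_2\in N^\circ$ and $u_2'\in U_{-\chi}$.

\emph{Step 2: crossing walls.} Let $v$ be regular. A small $g\in G$ is uniquely a product $u^-nu^+$ of small elements $u^-\in U_{-v}$, $n\in N^\circ$, $u^+\in U_v$. Put $s_v(g)=\ol{u^-}\,\ol n\,\ol{u^+}$. We claim that the germ of $s_v$ at $e$ does not depend on $v$.

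It suffices to compare $v$ and $v'$ in adjacent chambers. Let $w$ be a wall vector for $\chi$ between them, with $\chi(v)<0$. Then
\[
U_{-v}=U_{-w}U_{-\chi},\quad U_v=U_\chi U_w,\quad U_{-v'}=U_{-w}U_\chi,\quad U_{v'}=U_{-\chi}U_w .
\]
Factor $u^-$ and $u^+$ accordingly, and apply \eqref{eq:swap} to the three middle factors of $s_v(g)$. The result is $s_{v'}(g)$. This proves the claim.

\emph{Step 3: a section.} Let $s$ be the common germ, and let $g'$ be small. The description $s=s_v$ gives $s(u^-g')=\ol{u^-}s(g')$ and $s(ng')=\ol ns(g')$. The description $s=s_{-v}$ gives $s(u^+g')=\ol{u^+}s(g')$. Hence $s(gg')=s(g)s(g')$ for small $g$ and $g'$.

Since $G$ is simply connected, $s$ extends to a homomorphism $G\to\wh G/Z$. It sends $u$ to $\ol u$ on every $U_\chi$, so $s\circ\pi$ is the quotient map $\wh G\to\wh G/Z$. Therefore $\ker\pi=Z$ is central.

\emph{Step 4: the general case.} The group $\wh G$ is the same for $G$ and for its universal cover; the steps above used only the grading of $\mf g$. If $z\in\ker\pi$, then $z$ maps to the center of the universal cover. So $g\mapsto[z,g]$ takes central values and is a homomorphism. It is trivial because $\wh G$ is perfect.

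Similarly, if $\pi(d)=n\in N$, then $c_n$ and conjugation by $d$ cover the same automorphism of $G$. They differ by a homomorphism to the abelian group $\ker\pi$, and so they agree.
\end{proof}

\section{Topological properties of the action of $\wh G$}\label{sec:top}

Consider the manifold
\[
\mc X=\{(x,y)\in G\times Y:\pr(y)=Nx\}.
\]
We identify it with $G\times(L\backslash N)$ by writing $y=q(nx)$. For $a\in\BB$ and $u\in U_a$, define
\[
u*(x,y)=(ux,y'),\quad\text{where $y'$ is the point of $\ol W_a(y)$ over $Nux$.}
\]
If $y=q(nx)$, then $y'=\sigma_a(nun^{-1},nx)$. By Proposition \ref{prop:proj}, this defines continuous actions of the groups $U_a$, and they agree on the $U_\chi$. Hence they define an action $*$ of $\wh G$ on $\mc X$.

The \emph{model action} is $g*(x,Ln)=(\pi(g)x,Ln)$. By Proposition \ref{prop:proj}(2), the action $*$ is close to the model on \emph{bounded words}. This means words of bounded length with letters in fixed compact subsets of the $U_\chi$. The closeness is uniform for $x\in G$ and for $Ln$ in a compact set.

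The action $*$ commutes with the maps
\begin{equation}\label{eq:commuting}
(x,y)\mapsto(x\gamma,y\gamma),\quad\gamma\in\Gamma,\qquad\text{and}\qquad (x,y)\mapsto(x,\ol\alpha(a)y),\quad a\in A,
\end{equation}
because these maps respect $\pr$ and the foliations. The group $N$ acts on $\mc X$ by $n\cdot(x,y)=(nx,y)$. Checking on generators gives
\begin{equation}\label{eq:N}
n\cdot(g*p)=c_n(g)*(n\cdot p).
\end{equation}

\begin{lemma}\label{lem:free}
The image $\mc E$ of $\wh G$ in the homeomorphism group of $\mc X$ acts freely.
\end{lemma}

\begin{proof}
We first show that $\wh G$ and $N$ together act transitively. By Fact \ref{fact:baire} and Sard's theorem, some product map $U_{\chi_1}\times\dots\times U_{\chi_m}\to G$ is a submersion at some point. Appending the inverse word, we may assume that this point lies over $e$. So there is a continuous family of bounded words $\omega(g)$, defined for $g$ near $e$, with $\pi(\omega(g))=g$.

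Let $\xi$ range over a fixed ball in the orthogonal complement of the Lie algebra of $L$. The $Y$-coordinate of $\omega(\exp\xi)*(x,q(x))$ is continuous in $\xi$ and close to $q(\exp(\xi)x)$. By Fact \ref{fact:degree}, it covers a neighborhood of $q(x)$. The group $N$ is transitive on each fiber of $\mc X\to Y$. Hence the joint orbits are preimages of open subsets of the connected space $Y$, and there is only one orbit.

Suppose that $g\in\wh G$ fixes a point. The first coordinate shows that $g\in\ker\pi$. By Theorem \ref{thm:central} and \eqref{eq:N}, $g$ commutes with both actions. So it fixes every point.
\end{proof}

We use the following criterion of Gleason and Palais \cite[\S7]{GP}. \emph{A locally path-connected topological group that admits a continuous injection into a finite-dimensional metric space is a Lie group.}

\begin{proposition}\label{prop:Gprime}
There is a surjective homomorphism $\varphi:G'\to\mc E$ over $G$. The resulting action $*$ of $G'$ on $\mc X$ is continuous. On each fixed compact subset of $G'$ it is close to the model $(x,Ln)\mapsto(\pi'(g')x,Ln)$.
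\end{proposition}

\begin{proof}
Start with the compact-open topology on $\mc E$. Refine it by taking the path components of open sets as a basis. The result is a locally path-connected group topology, and continuous maps from locally path-connected spaces remain continuous \cite[\S3]{GP}. An orbit map $\mc E\to\mc X$ is a continuous injection by Lemma \ref{lem:free}. So $\mc E$ is a Lie group.

It is generated by continuous images of the $U_\chi$, hence connected. The first coordinate gives a continuous surjection $\mc E\to G$, whose kernel is central by Theorem \ref{thm:central}. The universal property of $\mf g'$ now gives a continuous homomorphism $\varphi:G'\to\mc E$ over $G$. Since $\mc E$ is perfect and is the product of $\varphi(G')$ and a central subgroup, $\varphi$ is onto.

The group $G'$ is perfect. By Fact \ref{fact:baire}, every element of a fixed compact set is a product of boundedly many commutators $[g_1,g_2]$, with $g_1,g_2$ in another fixed compact set. By the same fact, $\pi'(g_1)$ and $\pi'(g_2)$ are represented by bounded words $\omega_1$ and $\omega_2$. A commutator in a central extension does not depend on the lifts. Thus $\varphi([g_1,g_2])$ acts as the bounded word $[\omega_1,\omega_2]$, which proves the closeness.
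\end{proof}

For $n'\in N'$, define
\[
R_{n'}p=\pi'(n')^{-1}\cdot(n'*p).
\]
This map preserves the first coordinate and commutes with $\Gamma$. It commutes with $*$ by \eqref{eq:N} and the last assertion of Theorem \ref{thm:central}. It follows that $R_{n'}R_{m'}=R_{m'n'}$. So $R$ is a continuous right action of $N'$ on the fiber $\mc X_e\cong L\backslash N$ over $x=e$. On compact sets it is close to the action by right multiplication.

\section{Trivialization of small lattice homomorphisms}\label{sec:lattice}

The group $\Gamma'$ acts on $\mc X_e$ by
\[
T_\gamma p=(\gamma*p)\,\pi'(\gamma)^{-1}.
\]
This action commutes with $R$, and on compact sets it is close to the trivial action. Let $o=(e,q(e))$.

\begin{proposition}\label{prop:fixed}
If $\wt\alpha$ is sufficiently close to $\alpha$, then $T_\gamma o=o$ for all $\gamma\in\Gamma'$.
\end{proposition}

The proof is a form of the familiar rescaling argument that turns small homomorphisms into an additive one. The point is that it works without knowing the stabilizer of $o$ under $R$.

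\begin{proof}
Write $\operatorname{Lie}(N')=\mf l'\oplus\mf m$, where $\mf l'=\operatorname{Lie}(L')$, and fix norms on $\mf l'$ and $\mf m$. Fix $r>0$, independent of the perturbation, with two properties. First, $\xi\mapsto L'\exp\xi$ embeds the closed $r$-ball of $\mf m$. Second, the compact set
\[
\Omega=\{\exp(\xi+\zeta):\xi\in\mf m,\ \zeta\in\mf l',\ r\le|\xi|\le2r,\ |\zeta|\le2r\}
\]
is disjoint from $L'$. For a small perturbation, no element of $\Omega$ fixes $o$ under $R$. Consequently,
\begin{equation}\label{eq:cone}
R_{\exp(\xi+\zeta)}o=o\ \text{ and }\ |\xi|\le r\quad\Longrightarrow\quad|\xi|\le|\zeta| .
\end{equation}
Indeed, if $|\zeta|<|\xi|\le r$, then some power of $\exp(\xi+\zeta)$ lies in $\Omega$.

Suppose that the proposition fails along a sequence $\wt\alpha_\nu\to\alpha$. By Fact \ref{fact:degree}, for $\gamma$ in any compact set and $\nu$ large, we can choose $\xi_\nu(\gamma)$ in the $r$-ball of $\mf m$ with
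\[
T_\gamma o=R_{\exp\xi_\nu(\gamma)}o .
\]
Then $\xi_\nu\to0$ uniformly on compact sets.

Let $\xi_1,\xi_2,\xi_3$ be the values of $\xi_\nu$ at $\gamma_1,\gamma_2,\gamma_1\gamma_2$. Since $T$ commutes with $R$, the element $\exp\xi_1\exp\xi_2\exp(-\xi_3)$ fixes $o$. Its logarithm is
\[
\xi_1+\xi_2-\xi_3+O\big((|\xi_1|+|\xi_2|+|\xi_3|)^2\big).
\]
The linear term lies in $\mf m$. By \eqref{eq:cone}, it is bounded by a constant times the quadratic error. For large $\nu$ this gives $|\xi_3|\le2(|\xi_1|+|\xi_2|)$, and therefore
\begin{equation}\label{eq:almost}
|\xi_\nu(\gamma_1\gamma_2)-\xi_\nu(\gamma_1)-\xi_\nu(\gamma_2)|\le C\big(|\xi_\nu(\gamma_1)|+|\xi_\nu(\gamma_2)|\big)^2 .
\end{equation}

Let $\mf z_1$ be the closed unit ball of $\mf z$. Choose a finite symmetric set $K_0\subset\Gamma'$ which generates $\Gamma'/\exp\mf z$ and contains the exponential of a $\frac12$-net of $\mf z_1$. Then $K=K_0\cup\exp\mf z_1$ is a compact generating neighborhood of $e$ in $\Gamma'$. Put $\varepsilon_\nu=\sup_K|\xi_\nu|$. This number is positive, since otherwise all of $\Gamma'$ would fix $o$.

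By \eqref{eq:almost}, the maps $\xi_\nu/\varepsilon_\nu$ are eventually bounded on each power of $K$. Their pointwise limit along a nonprincipal ultrafilter is a homomorphism $\Gamma'\to\mf m$. It is bounded on $K$, hence continuous, hence zero by Lemma \ref{lem:T}. So along a subsequence,
\[
\max_{K_0}|\xi_\nu|=o(\varepsilon_\nu).
\]

Every element of $\exp\mf z_1$ has the form $\gamma_0z$ with $\gamma_0\in K_0$ and $z,z^2\in K$. Applying \eqref{eq:almost} to $z^2$ gives $|\xi_\nu(z)|\le\varepsilon_\nu/2+O(\varepsilon_\nu^2)$. Applying it to $\gamma_0z$ then gives $\varepsilon_\nu\le\varepsilon_\nu/2+o(\varepsilon_\nu)$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:G}
The action of $\wh G$ on $\mc X$ factors through a continuous action of $G$, and $\gamma*o=o\gamma$ for all $\gamma\in\Gamma$.
\end{corollary}

\begin{proof}
The subgroup $\ker\pi'\subset\Gamma'$ fixes $o$, so it acts trivially by Lemma \ref{lem:free}. Thus $\varphi$ induces a surjective section $G\to\mc E$ of the projection $\mc E\to G$. Hence that projection is an isomorphism. The last assertion is Proposition \ref{prop:fixed}.
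\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{The topological conjugacy}
Define $\phi:G\to Y$ by $x*o=(x,\phi(x))$. This map is continuous and satisfies $\pr\phi(x)=Nx$. By Corollary \ref{cor:G}, it is $\Gamma$-equivariant. It is close to $q$ on compact sets, and hence everywhere by equivariance. The action $R$ now factors through $N$, and
\begin{equation}\label{eq:R}
R_n(x*o)=(x,\phi(nx)).
\end{equation}

Let $S\subset N$ be the stabilizer of $o$ under $R$. Since $R$ commutes with $*$, it is also the stabilizer of each $x*o$. If $\phi(x')=\phi(x)$, then $x'\in Nx$. So by \eqref{eq:R}, the fibers of $\phi$ are exactly the cosets $Sx$. As $\phi$ is close to $q$, the closed subgroup $S$ lies in a small neighborhood of $L$.

We use a theorem of Montgomery and Zippin \cite[\S5.3]{MZ}. \emph{In a Lie group, a closed subgroup contained in a sufficiently small neighborhood of a given compact subgroup is conjugate into it by an element arbitrarily near the identity.} Choose a small $m\in N$ with $m^{-1}Sm\subset L$. Replace $o$ by $R_mo$, that is, replace $\phi(x)$ by $\phi(mx)$. All the properties above are retained, and now $S\subset L$.

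We claim that $S=L$. The map $\phi$ induces a continuous injection $S\backslash G\to L\backslash G$. So $\dim S=\dim L$, and $S$ contains the identity component $L^\circ$. For $\kappa\in L$, the point $\phi(\kappa)\in q(N)$ is close to $q(e)$. By Fact \ref{fact:degree}, it equals $\phi(n)$ for a small $n\in N$, so $\kappa\in Sn$. Then $n$ is a small element of $L$, whence $n\in L^\circ$ and $\kappa\in S$.

Therefore $\phi$ induces a continuous injective map $\ol\phi:M\to M$. By invariance of domain it is a homeomorphism, and it is close to the identity. In particular, $\phi$ is onto.

For $a\in A$, choose $m_a\in G$ with $\phi(m_a)=\ol\alpha(a)\phi(e)$. By Lemma \ref{lem:pr}, $m_a\in N$. The second map in \eqref{eq:commuting} and the map $R_{m_a}$ agree at $o$, and both commute with $*$. So they agree at every $x*o$, which means that
\[
\ol\alpha(a)\phi(x)=\phi(m_ax)\qquad\text{for all }x\in G .
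\]
The left side depends only on $Lx$. Hence $m_aLm_a^{-1}\subset L$, and $m_a\in N_L$ because $L$ is a compact Lie group. The same identity shows that $i(a)=Lm_a$ is a continuous homomorphism $A\to N_L/L$, close to $i_0$ on compact sets. Taking $h=\hh\circ\ol\phi$ proves part (1).

\subsection{Smoothness along coarse Lyapunov foliations}
Assume now that $\wt\alpha$ acts by $C^\infty$ diffeomorphisms. The perturbation is fixed, and constants may depend on it. Put $H=\hh\circ\phi:G\to Y$. By the definition of $*$ and Proposition \ref{prop:proj},
\begin{equation}\label{eq:leaves}
H(U_ax)=\wt W_a(H(x))\qquad\text{for }a\in\BB .
\end{equation}
By Lemma \ref{lem:embed}, $H$ is a topological embedding on each $U_ax$, and
\begin{equation}\label{eq:cap}
H(U_ax)\cap H(U_bx)=H((U_a\cap U_b)x).
\end{equation}

Fix $\chi$, and let $w$ and $a_\pm$ be as in \eqref{eq:apm}. The tangent bundle of $\wt W_{a_\pm}$ has the dominated splitting $\wt E^{\pm}\oplus\wt E_\chi$, where
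\[
\wt E^\pm=\bigoplus_{\pm\lambda(w)<0}\wt E_\lambda,\qquad \wt E_\chi=\bigoplus_{\lambda\in\chi}\wt E_\lambda .
\]
Here $\wt E^\pm$ is the fast part. Let $\wt W^\pm$ be the fast stable foliation tangent to it. We use the following standard result.

\begin{fact}\label{fact:fast}
The leaves of $\wt W_{a_\pm}$ are $C^\infty$, and $\wt W^\pm$ is a $C^\infty$ foliation of each of them. The local leaves, and foliation charts for $\wt W^\pm$ within them, can be taken of uniform size with uniform bounds on the derivatives of each order.
\end{fact}

This follows from the stable manifold theorem and the $C^r$ section theorem \cite[\S\S3, 5]{HPS}; compare \cite{KSa}. The graph transform for $\wt E^\pm$ contracts the fibers and covers the map $\wt\alpha(a_\pm)^{-1}$, which expands the leaves of $\wt W_{a_\pm}$. So the section theorem applies along these leaves for every $r$.

\begin{lemma}\label{lem:leaves}
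We have $H(U_{\pm w}x)=\wt W^\pm(H(x))$. The set $P(x)=H(U_\chi x)$ is a $C^\infty$ submanifold tangent to $\wt E_\chi$. Near $H(x)$ it coincides with a disc $D_x$ whose derivatives of each order are bounded uniformly in $x$.
\end{lemma}

\begin{proof}
The leaves of $\wt W^\pm$ are tangent to the stable bundles of both $a_\pm$ and $-a_\mp$. Also $U_{a_\pm}\cap U_{-a_\mp}=U_{\pm w}$. By \eqref{eq:leaves} and \eqref{eq:cap}, the set $H(U_{\pm w}x)$ is therefore a union of leaves of $\wt W^\pm$. Each is open in it by invariance of domain. Since the set is connected, it is a single leaf.

Take coordinates centered at $z=H(x)$ in which the spaces $\wt E_\lambda(z)$ are coordinate subspaces. The local leaf of $\wt W_{a_-}$ is a graph over $\wt E^-(z)\oplus\wt E_\chi(z)$, with zero derivative at $z$. Keep only those equations of the graph that correspond to the coordinates of $\wt E^+(z)$, and restrict them to the local leaf of $\wt W_{a_+}$. They have full rank at $z$. By the implicit function theorem, they cut out a uniformly smooth disc $D_x$ with tangent space $\wt E_\chi(z)$ at $z$.

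For $u\in U_\chi$ near $e$, the point $H(ux)$ lies in both local leaves, hence in $D_x$. Since $\dim D_x=\dim U_\chi$, invariance of domain shows that $P(x)$ and $D_x$ agree near $z$. This applies at every point of $P(x)$.
\end{proof}

For $g,x\in G$, consider the homeomorphism
\[
\tau_{g,x}:P(x)\to P(gx),\qquad \tau_{g,x}(H(ux))=H(ugx),\quad u\in U_\chi .
\]
These maps satisfy $\tau_{g'g,x}=\tau_{g',gx}\circ\tau_{g,x}$.

\begin{lemma}\label{lem:hol}
Every $\tau_{g,x}$ is a $C^\infty$ diffeomorphism. Its derivatives of each order at $H(x)$ are bounded, uniformly for $x\in G$ and for $g$ in a compact set.
\end{lemma}

\begin{proof}
First let $g\in U_{\pm w}$ be near $e$. The group $U_\chi$ normalizes $U_{\pm w}$, so
\[
ugx=(ugu^{-1})ux\in U_{\pm w}ux .
\]
By Lemma \ref{lem:leaves}, for $u$ near $e$ the points $H(ux)$ and $H(ugx)$ lie in one plaque of $\wt W^\pm$. Thus, near $H(x)$, the map $\tau_{g,x}$ is the holonomy of $\wt W^\pm$ between $D_x$ and $D_{gx}$. These are uniformly smooth transversals inside the leaf $\wt W_{a_\pm}(H(x))$. By Fact \ref{fact:fast}, $\tau_{g,x}$ is smooth near $H(x)$, with uniformly bounded derivatives. The required nearness of $g$ to $e$ is independent of $x$, because $H$ is uniformly continuous.

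The groups $U_w$ and $U_{-w}$ contain all $U_\psi$ with $\psi\neq\pm\chi$. Since the action is genuinely higher rank, they generate $G$. By Fact \ref{fact:baire}, every $g$ in a compact set is a product of boundedly many elements of the kind just treated. This gives smoothness near $H(x)$, and the bounds, for all $g$.

Finally, for $u_1\in U_\chi$ we have $\tau_{g,x}=\tau_{u_1gu_1^{-1},\,u_1x}$. So $\tau_{g,x}$ is also smooth near $H(u_1x)$. Its inverse is $\tau_{g^{-1},gx}$.
\end{proof}

We use the theorem of Bochner and Montgomery \cite[\S\S5.1, 5.2]{MZ}. \emph{A continuous action of a Lie group on a manifold by $C^\infty$ diffeomorphisms is jointly $C^\infty$.}

\begin{proposition}\label{prop:along}
For $\xi\in\mf u_\chi$, the derivatives $\frac{d^j}{dt^j}\big|_{t=0}H(\exp(t\xi)x)$ of all orders exist and are continuous in $x$.
\end{proposition}

\begin{proof}
For $u_0\in U_\chi$ we have $P(u_0)=P(e)$. So the maps
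\[
\tau_{u_0,e}:H(u)\mapsto H(uu_0)
\]
form a continuous right action of $U_\chi$ on $P(e)$. By Lemma \ref{lem:hol}, it is an action by $C^\infty$ diffeomorphisms. Hence the orbit map $u\mapsto H(u)$ is $C^\infty$.

Now $H(ux)=\tau_{x,e}(H(u))$. By Lemma \ref{lem:hol}, the derivatives in question exist and are bounded for $x$ in a compact set. They are then bounded for all $x$ by $\Gamma$-equivariance. The bound on the derivative of order $j+1$ makes the derivative of order $j$ a uniform limit of difference quotients of $H$. So it is continuous.
\end{proof}

\subsection{Global smoothness}
We use the subelliptic regularity theorem of Katok and Spatzier \cite[Theorem 2.1]{KS1} in the following form. \emph{Suppose that the iterated brackets of smooth nonvanishing vector fields $\xi_1,\dots,\xi_m$ span the tangent bundle, and that for each $j$ the brackets of length at most $j$ span a space of constant dimension. If $f$ is continuous and all the derivatives $\xi_i^jf$ exist and are continuous, then $f$ is $C^\infty$.}

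Apply this on $G/\Gamma$ to the vector fields given by bases of the $\mf u_\chi$. They generate $\mf g$, and the dimensions are constant by homogeneity. Embed $M$ in a Euclidean space. Proposition \ref{prop:along} then shows that the map $G/\Gamma\to M$ induced by $H$ is $C^\infty$. Hence $h$ is $C^\infty$.

It remains to show that the Lipschitz function $J(x)=|\det Dh(Lx\Gamma)|$ has no zeros. A translation of $M$ has constant Jacobian, which must be $1$. Therefore, for $a\in\BB$, the Jacobian of $\wt\alpha(a)$ is at least $3/4$. Choose $m_a$ close to $a$, so that $\Ad(m_a)$ contracts $\mf u_a$ by a factor of at least two. The conjugacy equation gives
\[
J(m_ax)=|\det D\wt\alpha(a)(H(x))|\,J(x).
\]
If $J(x)=0$, then $J(m_a^jx)=0$ for all $j\geq0$. For $u\in U_a$ it follows that
\[
J(ux)\le(4/3)^jJ(m_a^jux)\le C(4/3)^j2^{-j}\longrightarrow0 .
\]
So the zero set of $J$ is invariant under every $U_a$, and hence under $G$. It is not all of $G$, by Sard's theorem and the surjectivity of $h$. Therefore it is empty, and $h$ is a $C^\infty$ diffeomorphism. This proves part (2). \qed

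\end{document}
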